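\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{question}[definition]{Question}
\theoremstyle{definition}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\Der}{{\bf D}}
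\newcommand{\Mod}{\mathrm{Mod}\text{-}}
\newcommand{\StMod}{\underline{\mathrm{Mod}}\text{-}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\thick}{\mathrm{thick}}
\newcommand{\Lotimes}{\otimes^{\bf L}}

\title{The telescope conjecture fails for Noetherian rings\\ and for finite dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Over a commutative Noetherian ring, the localization of the derived category at a hereditary torsion theory is generated by Koszul complexes and, by a theorem of Neeman, there are no other smashing localizations. In this paper we show that this picture breaks down for non-commutative rings. We construct exact torsion theories whose acyclic complexes are not generated by perfect complexes, both over a two-sided Noetherian domain and over a local ring of Gabriel dimension one whose torsion theories are all stable and exact. We deduce that the telescope conjecture fails for an algebra of dimension six, for a finite dimensional algebra of global dimension two, for the stable category of a self-injective algebra, and for the derived category of a smooth rational surface.
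\end{abstract}

\section{Introduction}

Smashing localizations first appeared in stable homotopy theory, in the work of Bousfield \cite{Bou} and Ravenel \cite{Rav}. A localization of a compactly generated triangulated category is {\em smashing} if its local objects are closed under coproducts. The obvious way to produce one is to annihilate a set of compact objects, and the {\em telescope conjecture} for the given category asserts that there is no other way (see Definition \ref{def_smashing} and \cite{Kra00}). For spectra it was disproved by Burklund, Hahn, Levy and Schlank \cite{BHLS}.

\smallskip
For the derived category $\Der(R)$ of a ring, the conjecture was proved by Neeman \cite{Nee92a} when $R$ is commutative Noetherian, and by Krause and \v{S}\v{t}ov\'\i\v{c}ek \cite{KSt} when $R$ is hereditary. Further positive results concern Azumaya algebras \cite{Ant} and the stable categories of $p$-groups \cite{BIK} and of some tame self-injective algebras \cite{Sto}. Keller \cite{Kel} found a commutative counterexample, and Bazzoni and \v{S}\v{t}ov\'\i\v{c}ek \cite{BS} explained exactly when the conjecture fails for commutative rings of weak global dimension at most one. These counterexamples come from flat idempotent ideals inside the Jacobson radical, which Nakayama's Lemma rules out in a Noetherian ring. As far as we know, no Noetherian counterexample has been given.

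\smallskip
The problem arises naturally in relative homological algebra. Following work of Chach\'olski, Neeman, Pitsch and Scherer \cite{CNPS}, Virili \cite{Vir} identified the injective classes of injectives in a Grothendieck category with the hereditary torsion theories $\tau=(\T,\F)$, and showed that inverting the relative quasi-isomorphisms produces the derived category of the Gabriel quotient. For modules over a ring $R$, this is the localization of $\Der(R)$ with kernel
$$\K_\tau=\{X\in\Der(R): H^n(X)\in\T\ \text{ for all } n\in\Z\}\,.$$
If $R$ is commutative Noetherian, each $\K_\tau$ is generated by Koszul complexes and, by \cite{Nee92a}, the $\K_\tau$ are precisely the smashing subcategories. To carry the theory beyond commutative rings, \cite{Vir} works with three hypotheses: the category is stable, it is locally Noetherian, and its prime torsion theories are exact. Rings with these properties are called {\em effective}. Over them one has a vanishing theorem for local cohomology and, in finite Gabriel dimension, unbounded complexes can be resolved through their truncations (see also \cite{HPSV}). A further link between exactness of products and the telescope conjecture was found by Martini, Parra, Saor\'\i n and Virili \cite{MPSV}. This leads to the following

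\begin{question}\label{question}
\begin{enumerate}[\rm (1)]
\item Let $R$ be a Noetherian ring and let $\tau$ be an exact torsion theory, so that $\K_\tau$ is smashing. Is $\K_\tau$ generated by perfect complexes? Is this true at least when $R$ is effective?
\item Does the telescope conjecture hold for the derived category of every finite dimensional algebra? Does it hold for the stable category of every self-injective one?
\end{enumerate}
\end{question}

The second half of part (2) is the case from which Krause and Solberg \cite[Conjecture 7.9]{KS} derived what is now called the telescope conjecture for module categories. \v{S}aroch and \v{S}\v{t}ov\'\i\v{c}ek \cite{SS} proved a countable version of it.

\smallskip
In this paper we answer all of these questions in the negative. The starting point is an obstruction with no commutative counterpart. Let $k=R/\m$ be a residue field of $R$. A left module $N$ may satisfy $\Tor^R_*(k,N)=0$ and still contain a copy of $k$. If moreover $N$ is complete in a suitable sense, then every perfect complex annihilated by $-\otimes_RN$ is also annihilated by $-\otimes_Rk$ (Proposition \ref{obstruction}). We show that this happens for a large family of idealizer rings $R=k+Bf$, where $N$ is a module over a flat epimorphic image of $R$ (Theorem \ref{main_idealizer}).

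\smallskip
Two choices of $B$ settle part (1). A matrix ring over $k[[z]]$ gives a right effective local ring of Gabriel dimension one, with a non-zero smashing subcategory $\K_\tau$ that contains no non-zero compact object (Theorem \ref{main_effective}). A quantum plane gives a finitely generated graded domain which is Noetherian on both sides (Theorem \ref{main_domain}). Rings of the second kind were introduced by Stafford and Zhang \cite{SZ} for a different purpose, and were studied further by Rogalski \cite{Rog}.

\smallskip
For part (2) we use the fact that a failure of the conjecture propagates along suitable functors. In this way we reach the six dimensional algebra with quiver and relations
$$1\ \overset{a}{\underset{b}{\rightrightarrows}}\ 2\ \circlearrowleft u\,,\qquad u^2=0\,,\quad bu=0\,,$$
and an algebra of global dimension two with a single zero relation (Theorem \ref{main_fd}). By \cite{KSt}, global dimension two is the smallest possible. We then obtain a self-injective algebra whose stable category violates the conjecture, which disproves the conjecture of Krause and Solberg (Theorem \ref{main_stable} and Corollary \ref{cotorsion}). Finally, the conjecture fails for the derived category of the projective plane blown up at four collinear points (Theorem \ref{main_surface}). In contrast, it holds for the projective line \cite{KSt}, and its restriction to tensor ideals holds for Noetherian schemes \cite{AJS}.

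\smallskip
The Noetherian domain and the self-injective algebra require a non-zero scalar which is not a root of unity. The other examples exist over every field.

\subsection*{Structure of the paper}
Section \ref{sec_smashing} recalls the facts we need on smashing subcategories and exact torsion theories, and proves the transfer principle used in the last section.\\
Section \ref{sec_idealizers} contains the obstruction, the construction of flat epimorphisms from idealizers, and the answer to part (1) of Question \ref{question}.\\
Section \ref{sec_fd} answers part (2) and gives the applications to cotorsion pairs and to surfaces.

\subsection*{Notations and terminology}
Throughout, $k$ is a field. Modules are right modules unless otherwise stated, complexes are cochain complexes, and paths in a quiver are composed from left to right. A {\em perfect complex} is a bounded complex of finitely generated projective modules. Up to isomorphism, these are the compact objects of $\Der(R)$.

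\smallskip
Let $\D$ be a triangulated category with coproducts. We write $\D^c$ for its compact objects. For a class $\C$ of objects, $\thick(\C)$ and $\Loc(\C)$ are the thick and the localizing subcategory generated by $\C$, and $\C^\perp$ is the class of all $Y$ with $\Hom_\D(C[n],Y)=0$ for every $C\in\C$ and $n\in\Z$.

\smallskip
All torsion theories are hereditary. As in \cite{Vir}, a torsion theory is {\em stable} if its torsion class is closed under essential extensions, and {\em exact} if its section functor is exact. Semi-Artinian categories have Gabriel dimension zero.

\section{Torsion theories and smashing subcategories}\label{sec_smashing}

\subsection{Smashing subcategories}

\begin{definition}\label{def_smashing}
Let $\D$ be a compactly generated triangulated category. A subcategory $\K$ is {\em smashing} if it is the kernel of an exact functor having a fully faithful right adjoint that preserves coproducts. The {\em telescope conjecture holds for $\D$} if $\K=\Loc(\K\cap\D^c)$ for every smashing subcategory $\K$.
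\end{definition}

Equivalently, a localizing subcategory $\K$ is smashing if its inclusion has a right adjoint and $\K^\perp$ is closed under coproducts, see \cite{Kra10}. We call an exact functor between compactly generated categories {\em compact} if it preserves coproducts and compact objects. The following facts are standard.

\begin{lemma}\label{standard}
Let $\D$ be a compactly generated triangulated category. Then:
\begin{enumerate}[\rm (1)]
\item $\Loc(\C)\cap\D^c=\thick(\C)$ for every $\C\subseteq\D^c$;
\item a compact functor defined on $\D$ has a right adjoint, and this adjoint preserves coproducts;
\item for every set of objects $\G$, the inclusion $\Loc(\G)\to\D$ has a right adjoint;
\item every smashing subcategory is of the form $\Loc(\G)$ for a set $\G$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) see \cite[Lemma 2.2]{Nee92b}, for (2) see \cite[Theorems 4.1 and 5.1]{Nee96}, and for (3) see \cite[Section 7.2]{Kra10}. As for (4), the right adjoint $\D\to\K$ of the inclusion is essentially surjective and preserves coproducts, so it sends a set of generators of $\D$ to a set of generators of $\K$.
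\end{proof}

\subsection{Transfer of the telescope conjecture}

The next proposition is formal, and special cases of it are familiar. We include the proof since we need part (2) in this generality.

\begin{proposition}\label{transfer}
Let $\D$ and $\E$ be compactly generated triangulated categories and suppose that one of the following conditions holds:
\begin{enumerate}[\rm (1)]
\item there is a compact functor $Q:\E\to\D$ whose right adjoint is fully faithful;
\item there are a compact functor $F:\D\to\E$ and an exact functor $G:\E\to\D$ preserving coproducts such that, for every $X\in\D$, the object $GFX$ is a finite non-empty direct sum of shifts of $X$.
\end{enumerate}
If the telescope conjecture fails for $\D$, then it fails for $\E$.
\end{proposition}
\begin{proof}
Assume that the conjecture holds for $\E$ and let $\K\subseteq\D$ be smashing.

\smallskip\noindent
(1) Write $\K$ as the kernel of a functor $L$ as in Definition \ref{def_smashing}. By Lemma \ref{standard}(2), the right adjoint of $LQ$ is fully faithful and preserves coproducts. So $Q^{-1}(\K)$ is smashing, and it equals $\Loc(\C)$ for some $\C\subseteq\E^c$. Since $Q$ is essentially surjective, $\K=\Loc(Q\C)$, and $Q\C\subseteq\D^c$.

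\smallskip\noindent
(2) Write $\K=\Loc(\G)$ for a set $\G$ and put $\K'=\Loc(F\G)$, so that $F\K\subseteq\K'$. An object lies in $\K'^\perp$ if and only if the right adjoint of $F$ sends it into $\K^\perp$. By parts (2) and (3) of Lemma \ref{standard}, $\K'$ is smashing. Hence $\K'=\Loc(\C)$ for some $\C\subseteq\E^c$.

Every $C\in\C$ lies in $\Loc(F\D^c)$, hence in $\thick(F\D^c)$. Since $GF$ preserves compact objects, $GC$ is compact. Moreover $GC\in\Loc(GF\G)\subseteq\K$. Finally, if $X\in\K$, then a shift of $X$ is a summand of $GFX\in\Loc(G\C)$. Therefore $\K=\Loc(G\C)$.
\end{proof}

A ring homomorphism $R\to S$ is a {\em homological epimorphism} \cite{GL} if the multiplication $S\Lotimes_RS\to S$ is a quasi-isomorphism. In this case the restriction $\Der(S)\to\Der(R)$, which is right adjoint to $-\Lotimes_RS$, is fully faithful.

\begin{corollary}\label{transfer_rings}
Suppose that the telescope conjecture fails for $\Der(R)$. Then it fails for $\Der(R')$ in each of the following cases:
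\begin{enumerate}[\rm (1)]
\item there is a homological epimorphism $R'\to M_n(R)$;
\item $R\cong eR'e$ for an idempotent $e\in R'$;
\item $R$ is a retract of $R'$, that is, the identity of $R$ factors through $R'$ in the category of rings.
\end{enumerate}
\end{corollary}
\begin{proof}
In case (1), take $Q=-\Lotimes_{R'}M_n(R)$ followed by the Morita equivalence. In case (2), take $F=-\Lotimes_ReR'$ and $G=(-)e$. In case (3), take $F=-\Lotimes_RR'$ and $G=-\Lotimes_{R'}R$.
\end{proof}

\subsection{Exact torsion theories}

By a {\em flat epimorphism} we mean a ring homomorphism $R\to S$ such that $S$ is a flat left $R$-module and the multiplication $S\otimes_RS\to S$ is bijective.

\begin{lemma}\label{flat_epi}
Let $R\to S$ be a flat epimorphism. Then $\T=\{M\in\Mod R:M\otimes_RS=0\}$ is the torsion class of an exact torsion theory $\tau$, whose quotient category is $\Mod S$. Furthermore, $\K_\tau$ is the kernel of $-\otimes_RS:\Der(R)\to\Der(S)$, and it is smashing.
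\end{lemma}
\begin{proof}
The first statement is classical \cite[Chapter XI]{Ste}: the quotient functor is $-\otimes_RS$ and the section functor is the restriction of scalars. The second follows because $-\otimes_RS$ commutes with cohomology and $R\to S$ is a homological epimorphism.
\end{proof}

\section{Idealizer rings}\label{sec_idealizers}

\subsection{Laurent filtrations}
In this subsection $R$ is a $k$-algebra and $\m$ is a two-sided ideal with $R/\m=k$.

\begin{definition}
A {\em Laurent filtration} of a left $R$-module $L$ is a descending chain of submodules $(F^n)_{n\in\Z}$ such that $\m F^n\subseteq F^{n+1}$ for all $n$, $\bigcup_nF^n=L$, and the map $L\to\varprojlim_nL/F^n$ is bijective.
\end{definition}

\begin{lemma}\label{amplitude}
Let $C$ be a perfect complex and let $i\in\Z$ be such that $H^j(C\otimes_Rk)=0$ for all $j<i$. If a left module $L$ has a Laurent filtration, then $H^j(C\otimes_RL)=0$ for all $j<i$.
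\end{lemma}
\begin{proof}
Each $F^n/F^{n+1}$ is a direct sum of copies of $k$. So the claim holds for these modules and, by induction, for $F^n/F^p$ with $p\geq n$. The terms of $C$ are finitely generated projective, hence $C\otimes_RF^n$ is the inverse limit of the complexes $C\otimes_RF^n/F^p$, and the transition maps are surjective. The exact sequence
$$0\to{\varprojlim_p}^1H^{j-1}(C\otimes_RF^n/F^p)\to H^j(C\otimes_RF^n)\to\varprojlim_pH^j(C\otimes_RF^n/F^p)\to0$$
proves the claim for $F^n$. To conclude, take the direct limit as $n\to-\infty$.
\end{proof}

\begin{proposition}\label{obstruction}
Let $N$ be a left $R$-module with a Laurent filtration, and suppose that $\m v=0$ for some non-zero $v\in N$. If $C$ is a perfect complex and $C\otimes_RN$ is acyclic, then $C\otimes_Rk$ is acyclic.
\end{proposition}
\begin{proof}
The line $kv$ is a submodule isomorphic to $k$. For large $p$ we have $v\notin F^p$, so the sequence
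$$0\to kv\to N/F^p\to N/(F^p+kv)\to0$$
is exact. Taking the inverse limit shows that the images of the $F^n$ form a Laurent filtration of $N/kv$.

Suppose that $C\otimes_Rk$ is not acyclic, and let $i$ be the least integer with $H^i(C\otimes_Rk)\neq0$. In the exact sequence
$$H^{i-1}(C\otimes_RN/kv)\to H^i(C\otimes_Rk)\to H^i(C\otimes_RN)\,,$$
the first term vanishes by Lemma \ref{amplitude} and the last one by hypothesis. This is a contradiction.
\end{proof}

\subsection{Flat epimorphisms from idealizers}
Let $B$ be a $k$-algebra and let $x\in B$ be a non-zero-divisor with $xB=Bx$. We denote by $S=B[x^{-1}]$ the Ore localization at the powers of $x$. Given $f\in B$ with $Bf\neq B$, we put
$$\m=Bf\qquad\text{and}\qquad R=k+Bf\,.$$
Then $R$ is a subalgebra of $B$ and $\m$ is a two-sided ideal of $R$ with $R/\m=k$.

\begin{lemma}\label{idealizer_flat}
If $x^r\in BfB$ for some $r\geq 1$, then $R\to S$ is a flat epimorphism and $k\otimes_RS=0$.
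\end{lemma}
\begin{proof}
Let $M$ be an $R$-module and let $j\geq1$. The right multiplications of $B$ make $\Tor_j^R(M,B)$ into a right $B$-module. Right multiplication by $f$ factors as $B\to Bf\subseteq R\subseteq B$, that is, through a free left $R$-module. Hence $f$ annihilates $\Tor^R_j(M,B)$. The annihilator of a module is a two-sided ideal, so it contains $x^r$. As a left $R$-module, $S$ is the direct limit of the sequence $B\to B\to\cdots$ of right multiplications by $x$. It follows that $\Tor^R_j(M,S)=0$, so $S$ is flat.

The right ideal $\m S=BfBS$ of $S$ contains the unit $x^r$. Therefore $k\otimes_RS=S/\m S=0$.

Since $B\m\subseteq R$, the right $R$-module $B/R$ is a direct sum of copies of $k$. Thus $R\otimes_RS\to B\otimes_RS$ is bijective, and so is the multiplication $B\otimes_RS\to S$. We conclude that
$$S\otimes_RS\cong S\otimes_B(B\otimes_RS)\cong S\otimes_BS\cong S\,.\qedhere$$
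\end{proof}

The following theorem is the source of all our examples.

\begin{theorem}\label{main_idealizer}
In the above notation, suppose that:
\begin{enumerate}[\rm (a)]
\item some power of $x$ belongs to $BfB$;
\item there is a left $S$-module $N$, on which $f$ does not act injectively, that has a Laurent filtration as an $R$-module.
\end{enumerate}
Let $\tau$ be the exact torsion theory associated with the flat epimorphism $R\to S$. Then $k\in\K_\tau$, while $C\otimes_Rk$ is acyclic for every perfect complex $C\in\K_\tau$. In particular, the smashing subcategory $\K_\tau$ is not generated by compact objects, and the telescope conjecture fails for $\Der(R)$.
\end{theorem}
\begin{proof}
By Lemmas \ref{flat_epi} and \ref{idealizer_flat}, $\K_\tau$ is smashing and contains $k$. Let $C\in\K_\tau$ be perfect. Then $C\otimes_RS$ is a bounded acyclic complex of projective $S$-modules, so it is contractible, and $C\otimes_RN\cong(C\otimes_RS)\otimes_SN$ is acyclic. By (b) there is a non-zero $v\in N$ with $fv=0$, and so with $\m v=0$. By Proposition \ref{obstruction}, $C\otimes_Rk$ is acyclic.

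Thus all the compact objects of $\K_\tau$ lie in the kernel of $-\Lotimes_Rk$. This kernel is a localizing subcategory and it does not contain $k$.
\end{proof}

\subsection{Rings of matrices}

\begin{example}\label{dieudonne}
Let $B=M_2(k[z])$, with matrix units $e_{ij}$, and let $x=z\cdot1$ and $f=ze_{11}$. Then $x=f+e_{21}fe_{12}\in BfB$. Let $N=k((z))^2$ be the module of column vectors, filtered by $F^n=z^nk[[z]]^2$. This is a Laurent filtration because $Bf\subseteq zB$, and $f$ annihilates the second basis vector. So Theorem \ref{main_idealizer} applies to $R_0=k+Bf$.

Put $t=ze_{11}$ and $u=ze_{21}$. The elements $t^j$ and $ut^j$, for $j\geq0$, form a basis of $R_0$, and
$$R_0\cong k\langle t,u\rangle/(u^2,\,tu)\,.$$
Up to taking the opposite ring and changing coefficients, this is Dieudonn\'e's example of a ring which is Noetherian on one side only \cite[Chapter I]{CE}.
\end{example}

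The complete version of this example satisfies all the hypotheses used in \cite{Vir}.

\begin{theorem}\label{main_effective}
Let $R=k+M_2(k[[z]])\,ze_{11}$. Then $R$ is a right Noetherian local ring of Gabriel dimension one, and every torsion theory on $\Mod R$ is stable and exact. In particular, $R$ is right effective. There is exactly one torsion theory $\tau$ which is neither trivial nor improper, and $\K_\tau$ is a non-zero smashing subcategory with no non-zero compact object.
\end{theorem}
\begin{proof}
As in Example \ref{dieudonne}, Theorem \ref{main_idealizer} applies with $B=M_2(k[[z]])$ and $S=M_2(k((z)))$. Let $\tau=(\T,\F)$ be the resulting exact torsion theory. The elements of $1+\m$ are invertible in $R$, so $R$ is local. Over a local ring, a perfect complex $C$ such that $C\otimes_Rk$ is acyclic is contractible. Hence $\K_\tau$ has no non-zero compact object.

Let $t$ and $u$ be as before and consider the subring $V=k[[t]]$. Then $R=V\oplus uV$ is a finitely generated right $V$-module, so $R$ is right Noetherian. Furthermore, $uV$ is an ideal of square zero and $R/uV\cong V$. Every $R$-module is thus an extension of two $R/uV$-modules, so a torsion class in $\Mod R$ is determined by the $R/uV$-modules it contains. The discrete valuation ring $V$ has just three torsion theories. Since $k\in\T$ and $R\notin\T$, the torsion theories on $\Mod R$ are the trivial one, the improper one and $\tau$. Moreover, $\T$ consists of the modules in which every element is annihilated by a power of $t$. These are the semi-Artinian modules, and the quotient category $\Mod S$ is semisimple, so the Gabriel dimension is one.

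It remains to check that $\tau$ is stable. Let $M$ be an essential extension of a torsion module, and suppose that $w\in M$ is not annihilated by any power of $t$. Since $tVu=0$, the $V$-module $wtV\cong V$ is an $R$-submodule of $M$. It is non-zero and has no torsion, which is a contradiction.
\end{proof}

\subsection{A Noetherian domain}
Fix $q\in k\setminus\{0\}$ which is not a root of unity, and let
$$B=k\langle x,y\rangle/(yx-qxy)\,,\qquad f=y-x\,,\qquad R_q=k+Bf\,.$$
The quantum plane $B$ is a graded Noetherian domain with basis $\{x^iy^j\}$, and $xB=Bx$. We have
\begin{equation}\label{xsquare}
fx-qxf=(q-1)x^2\,,
\end{equation}
so $x^2\in BfB$. The next lemma is essentially due to Stafford and Zhang \cite{SZ}. We give a proof for the ring at hand.

\begin{lemma}\label{noetherian}
The ring $R_q$ is left and right Noetherian.
\end{lemma}
\begin{proof}
We first claim that $fB+Bg$ has finite codimension in $B$ for every non-zero homogeneous $g\in B$. Let $v_n$ be the class of $x^n$ in $B/fB$. From $x^ny=q^{-n}yx^n$ we get $v_nx=v_{n+1}$ and $v_ny=q^{-n}v_{n+1}$, so the $v_n$ span $B/fB$. If $g=\sum_jc_jx^{d-j}y^j$, then
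$$v_ng=\Big(\sum_jc_j\gamma_jq^{-nj}\Big)v_{n+d}\,,$$
where the $\gamma_j$ are powers of $q$ that do not depend on $n$. The scalars $q^{-n}$ are pairwise distinct, so the coefficient vanishes for only finitely many $n$. This proves the claim.

Next, $B$ is a finitely generated left $R_q$-module. Indeed, $BfB=\sum_iBfb_i$ for finitely many $b_i\in B$, and $B=k+kx+BfB$ by \eqref{xsquare}.

Let now $L$ be a non-zero graded left ideal of $R_q$. Then $J=BfL$ is a non-zero graded left ideal of $B$ contained in $L$. It is finitely generated over $B$, hence over $R_q$. By the claim, left multiplication by $f$ maps $(B/J)_n$ onto $(B/J)_{n+1}$ for large $n$. These spaces are finite dimensional, so the map is bijective for large $n$. Since $f$ annihilates $L/J$, this module is finite dimensional, and $L$ is finitely generated. A non-negatively graded ring whose graded left ideals are finitely generated is left Noetherian.

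Finally, the anti-automorphism of $B$ exchanging $x$ and $y$ maps $R_q$ onto $k+fB$, and $\lambda+bf\mapsto\lambda+fb$ is an isomorphism of algebras $R_q\to k+fB$. So $R_q$ is isomorphic to its opposite ring.
\end{proof}

\begin{theorem}\label{main_domain}
The algebra $R_q$ is a finitely generated, connected graded, two-sided Noetherian domain of Gelfand--Kirillov dimension two. The inclusion $R_q\to B[x^{-1}]$ is a flat epimorphism and, for the associated exact torsion theory $\tau$, the smashing subcategory $\K_\tau$ is not generated by compact objects. In particular, the telescope conjecture fails for $\Der(R_q)$.
\end{theorem}
\begin{proof}
The first statement follows from Lemma \ref{noetherian} and from the equality $\dim_k(R_q)_n=n$ for $n\geq1$. For the rest we apply Theorem \ref{main_idealizer}. Condition (a) holds by \eqref{xsquare}. For (b), let $N=k((z))$ with the action
$$x\cdot g(z)=z\,g(z)\,,\qquad y\cdot g(z)=z\,g(qz)\,.$$
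These operators satisfy $yx=qxy$ and $x$ acts bijectively, so $N$ is a left $B[x^{-1}]$-module. The submodules $z^nk[[z]]$ form a Laurent filtration over $R_q$, and $f\cdot1=0$.
\end{proof}

\begin{remark}
The ring $R_q$ has no substitute for the Koszul complex of its augmentation ideal. Indeed, let $C$ be a perfect complex whose cohomology modules have finite length, with all composition factors isomorphic to $k$. Then $C\in\K_\tau$, so $C\otimes_{R_q}k$ is acyclic. If $C$ were not acyclic, its highest non-zero cohomology module would map onto $k$ and would give a non-zero cohomology group of $C\otimes_{R_q}k$. Hence $C$ is acyclic.
\end{remark}

\section{Finite dimensional algebras}\label{sec_fd}

\subsection{Three small algebras}
Neeman, Ranicki and Schofield \cite{NRS} showed that every finitely presented algebra is Morita equivalent to a universal localization of a finite dimensional one. Such a localization need not be a homological epimorphism. For the algebra $R_0$ of Example \ref{dieudonne}, however, there is one that is. Consider the subspaces $D=k+ku$ and $M=D\oplus kt$ of $R_0$. Then $D\cong k[u]/(u^2)$ is a subalgebra and $M\cong D\oplus k$ is a right $D$-submodule. We define
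$$\Lambda_0=\begin{pmatrix}k&M\\0&D\end{pmatrix}\subseteq M_2(R_0)\,.$$
This is the six dimensional algebra displayed in the Introduction, with the arrows $a$ and $b$ corresponding to the elements $1$ and $t$ of $M$.

\begin{proposition}\label{hom_epi}
The inclusion $\Lambda_0\to M_2(R_0)$ is a homological epimorphism.
\end{proposition}
\begin{proof}
Write $R=R_0$ and $\Lambda=\Lambda_0$. Let $P$ be the right $\Lambda$-module of rows and $Q$ the left $\Lambda$-module of columns, of length two with entries in $R$. We have to show that the multiplication $P\Lotimes_\Lambda Q\to R$ is a quasi-isomorphism.

A right $\Lambda$-module is a pair $(Y_1,Y_2)$, consisting of a vector space and a $D$-module, together with a $D$-linear map $Y_1\otimes_kM\to Y_2$. There is an exact sequence
$$0\to(0,R\otimes_kM)\to(R,R\otimes_kM)\oplus(0,R)\to P\to0\,,$$
whose first map sends $r\otimes m$ to $(-r\otimes m,\,rm)$. The module $(R,R\otimes_kM)$ is projective, and its tensor product with $Q$ is $R\otimes_kR$. For a $D$-module $Y$ we have $(0,Y)\Lotimes_\Lambda Q\cong Y\Lotimes_DR\cong Y\otimes_DR$, because $R$ is a free left $D$-module on the powers of $t$. So $P\Lotimes_\Lambda Q$ is represented by the two-term complex
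$$R\otimes_kM\otimes_DR\to(R\otimes_kR)\oplus(R\otimes_DR)\,,\qquad r\otimes m\otimes r'\mapsto(-r\otimes mr',\,rm\otimes r')\,.$$
The summand of the source coming from $D\subseteq M$ projects isomorphically onto $R\otimes_kR$. We cancel these two terms and use the identifications $kt\otimes_DR\cong R/uR\cong k[t]$ and $R\otimes_DR\cong R\otimes_kk[t]$. What remains is
$$R\otimes_kk[t]\to R\otimes_kk[t]\,,\qquad r\otimes p\mapsto rt\otimes p-r\otimes tp\,.$$
This map is injective, as one sees by looking at the highest power of $t$ in the second factor. The multiplication identifies its cokernel with $R$.
\end{proof}

To lower the global dimension, we replace $D$ by its Auslander algebra. Let $\Lambda_1$ be the algebra with vertices $1,2,3$, arrows
$$a:1\to2\,,\qquad c:1\to3\,,\qquad p:2\to3\,,\qquad i:3\to2\,,$$
and the single relation $ip=0$. A basis is given by $e_1,e_2,e_3,a,c,p,i,ap,ci,pi,api$. Finally, let $\Lambda_2=\Lambda_0\ltimes\Hom_k(\Lambda_0,k)$ be the trivial extension of $\Lambda_0$.

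\begin{theorem}\label{main_fd}
Over every field $k$, the telescope conjecture fails for the derived categories of the following algebras:
\begin{enumerate}[\rm (1)]
\item the monomial algebra $\Lambda_0$, of dimension $6$;
\item the monomial algebra $\Lambda_1$, of dimension $11$ and global dimension $2$;
\item the symmetric algebra $\Lambda_2$, of dimension $12$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The conjecture fails for $\Der(R_0)$ by Example \ref{dieudonne}. Apply Proposition \ref{hom_epi} and Corollary \ref{transfer_rings}(1).

\smallskip\noindent
(2) For $e=e_1+e_2$, the algebra $e\Lambda_1e$ has basis $e_1,e_2,a,ci,pi,api$. It is isomorphic to $\Lambda_0$, with $b=ci$ and $u=pi$, so Corollary \ref{transfer_rings}(2) applies. The radical of $e_1\Lambda_1$ is isomorphic to $e_2\Lambda_1\oplus e_3\Lambda_1$, that of $e_2\Lambda_1$ is isomorphic to $e_3\Lambda_1$, and that of $e_3\Lambda_1$ is the simple module at the vertex $2$. Hence the simple modules have projective dimensions $1$, $1$ and $2$.

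\smallskip\noindent
(3) The algebra $\Lambda_0$ is a retract of $\Lambda_2$, so Corollary \ref{transfer_rings}(3) applies.
\end{proof}

\subsection{Application: stable categories and cotorsion pairs}
Let $\Gamma$ be a finite dimensional self-injective algebra. Its stable category $\StMod\Gamma$ is compactly generated by the finite dimensional modules. Taking cocycles in degree zero gives an equivalence from the homotopy category of acyclic complexes of projective $\Gamma$-modules to $\StMod\Gamma$, and we identify the two categories.

We use the quantum exterior algebra, in the way introduced by Schulz \cite{Sch}. Fix $q\in k\setminus\{0\}$ which is not a root of unity and let
$$\Delta=k\langle x,y\rangle/(x^2,\,y^2,\,yx+qxy)\,,\qquad f_n=y-q^nx\quad(n\in\Z)\,.$$
This is a Frobenius algebra of dimension four. Let $T$ be the complex with $T^n=\Delta$ for all $n$, whose $n$-th differential is left multiplication by $f_n$.

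\begin{lemma}\label{schulz}
The complex $T$ is acyclic. For the left module $L=\Delta/\Delta f_0$, the complex $T\otimes_\Delta L$ has one dimensional cohomology in degrees $0$ and $1$, and no other cohomology.
\end{lemma}
\begin{proof}
We have $f_{n+1}f_n=-q^nyx-q^{n+1}xy=0$, and $f_n\Delta=kf_n+kxy$ has dimension two. So $T$ is an acyclic complex. The module $L$ has basis $1,x$, and $f_n$ acts on it by $1\mapsto(1-q^n)x$ and $x\mapsto0$. Thus the $n$-th differential of $T\otimes_\Delta L$ has rank one for $n\neq0$, and it vanishes for $n=0$.
\end{proof}

\begin{theorem}\label{main_stable}
The algebra $\Gamma=\Lambda_2\otimes_k\Delta$ is self-injective of dimension $48$, and the telescope conjecture fails for $\StMod\Gamma$.
\end{theorem}
\begin{proof}
A tensor product of Frobenius algebras is Frobenius. Identify $\Der(\Lambda_2)$ with the homotopy category of K-projective complexes of projective modules and define
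$$F:\Der(\Lambda_2)\to\StMod\Gamma\,,\quad X\mapsto X\otimes_kT\,,\qquad\qquad G:\StMod\Gamma\to\Der(\Lambda_2)\,,\quad Y\mapsto Y\otimes_\Delta L\,.$$
Here $X\otimes_kT$ is totalized with direct sums. Its terms are projective, and it is acyclic because $T$ is contractible over $k$. Both functors are exact and preserve coproducts. The cocycles of $F(\Lambda_2)$ are finite dimensional, so $F$ is compact. By Lemma \ref{schulz},
$$GFX\cong X\otimes_k(T\otimes_\Delta L)\cong X\oplus X[-1]\,.$$
The result follows from Theorem \ref{main_fd}(3) and Proposition \ref{transfer}(2).
\end{proof}

The telescope conjecture for module categories \cite{KS,SS} states that a hereditary cotorsion pair $(\mathcal A,\mathcal B)$, in which both classes are closed under direct limits, is of {\em finite type}. Over a finite dimensional algebra, this means that $\mathcal B$ is the $\Ext^1$-orthogonal of the finite dimensional modules in $\mathcal A$.

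\begin{corollary}\label{cotorsion}
The telescope conjecture for module categories fails for the algebra $\Gamma$ of Theorem \ref{main_stable}.
\end{corollary}
\begin{proof}
Let $\K\subseteq\StMod\Gamma$ be a smashing subcategory not generated by compact objects, and let $\mathcal A$ and $\mathcal B$ be the classes of modules lying in $\K$ and in $\K^\perp$ respectively. By \cite[Section 7]{KS}, for any smashing subcategory of the stable category of a self-injective Artin algebra, these two classes form a hereditary cotorsion pair and are closed under direct limits.

Let $\C$ be the class of finite dimensional modules in $\mathcal A$. It is closed under shifts in the stable category, so its $\Ext^1$-orthogonal is $\C^\perp$. If the pair were of finite type, then $\K^\perp=\C^\perp$, and therefore $\K=\Loc(\C)$. This is a contradiction.
\end{proof}

\subsection{Application: a rational surface}
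Let $\ell\subseteq\PP^2_k$ be a line and let $Z\subseteq\ell$ be a smooth subscheme of length four, for example four rational points. Let $\pi:X\to\PP^2_k$ be the blow-up at $Z$. The derived category $\Der(X)$ of quasi-coherent sheaves is compactly generated, and vector bundles are compact objects \cite{Nee96}.

Denote by $H$ the pull-back of a line, by $E$ the exceptional divisor, and by $C\sim H-E$ the strict transform of $\ell$. Then $C\cong\PP^1_k$, $C^2=-3$ and $H\cdot C=1$. Let $\sigma$ be the section of $\OO(C)$ that defines $C$. We construct a vector bundle by the method of universal extensions of Hille and Perling \cite{HP}.

\begin{lemma}\label{bundle}
There is a vector bundle $\mathcal U$ on $X$ such that $\Ext^n(\mathcal U,\mathcal U)=0$ for $n>0$ and
$$\End(\mathcal U)\cong\begin{pmatrix}k&A\oplus k^4\\0&A\end{pmatrix},\qquad\text{where }\ A=k[u_1,u_2]/(u_1,u_2)^2$$
and the radical of $A$ acts on $k^4$ as zero.
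\end{lemma}
\begin{proof}
Since ${\bf R}\pi_*\OO={\bf R}\pi_*\OO(E)=\OO_{\PP^2}$, the line bundles $\OO(-H)$, $\OO(-C)$ and $\OO(-H-C)$ have no cohomology, while $\OO$ and $\OO(H)$ have no higher cohomology. The sequences
$$0\to\OO\to\OO(C)\to\OO_C(-3)\to0\,,\qquad0\to\OO(H)\to\OO(H+C)\to\OO_C(-2)\to0$$
show that $\OO(C)$ and $\OO(H+C)$ have no $H^2$, and that
\begin{align*}
H^0(\OO(C))&=k\sigma\,,&W:=H^1(\OO(C))&\cong H^1(\OO_C(-3))\cong k^2\,,\\
H^0(\OO(H+C))&=\sigma H^0(\OO(H))\cong k^3\,,&H^1(\OO(H+C))&\cong H^1(\OO_C(-2))\cong k\,.
\end{align*}
Consider the extension whose class is the identity element of $W\otimes W^*$:
\begin{equation}\label{universal}
0\to\OO(C)\otimes W^*\xrightarrow{\ \iota\ }\mathcal V\xrightarrow{\ \rho\ }\OO\to0\,.
\end{equation}

Apply $\Hom(-,\OO(C))$ to \eqref{universal}. The connecting map $W\to H^1(\OO(C))$ is bijective, so $\Ext^*(\mathcal V,\OO(C))$ is spanned by $\sigma\rho$. Applying $\Hom(-,\OO)$ and $\Hom(-,\OO(-H))$, we find that $\Ext^*(\mathcal V,\OO)$ is spanned by $\rho$ and that $\Ext^*(\mathcal V,\OO(-H))=0$. It follows that $\mathcal V$ has no higher self-extensions and that $\End(\mathcal V)=k\oplus W^*$, where $w\in W^*$ acts as $\iota\circ(\sigma\otimes w)\circ\rho$. Since $\rho\iota=0$, this algebra is isomorphic to $A$.

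Twisting \eqref{universal} by $\OO(H)$ gives $H^2(\mathcal V(H))=0$ and an exact sequence
$$0\to\sigma H^0(\OO(H))\otimes W^*\to H^0(\mathcal V(H))\to H^0(\OO(H))\xrightarrow{\ \delta\ }\Hom_k\big(W,H^1(\OO(H+C))\big)\to H^1(\mathcal V(H))\to0\,.$$
Here $\delta(s)$ is multiplication by $s$. By Serre duality on $C$, the map $\delta$ is identified with the restriction $H^0(\OO(H))\to H^0(\OO_C(1))$. So it is onto, and its kernel is spanned by the equation $s_0$ of $\ell$. Hence $\mathcal V(H)$ has no higher cohomology and $H^0(\mathcal V(H))$ has dimension seven.

Let $m\in H^0(\mathcal V(H))$ be a preimage of $s_0$. For $w\in W^*$ we have $w\cdot m=\sigma s_0\otimes w$, so $Am\cong A$. The six dimensional subspace $\sigma H^0(\OO(H))\otimes W^*$ is annihilated by the radical of $A$. Choosing in it a complement of $\sigma s_0\otimes W^*$, we obtain $H^0(\mathcal V(H))\cong A\oplus k^4$. The bundle $\mathcal U=\OO(H)\oplus\mathcal V^\vee$ has the required properties.
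\end{proof}

\begin{theorem}\label{main_surface}
Let $X$ be the blow-up of $\PP^2_k$ at a smooth subscheme of length four contained in a line. Then the telescope conjecture fails for $\Der(X)$.
\end{theorem}
\begin{proof}
Let $\Lambda=\End(\mathcal U)$ be the algebra of Lemma \ref{bundle} and put $D=k+ku_1\subseteq A$. As a vector space,
$$\Lambda=\begin{pmatrix}k&D\oplus k\\0&D\end{pmatrix}\oplus\begin{pmatrix}0&ku_2\oplus k^3\\0&ku_2\end{pmatrix}.$$
The first summand is a subalgebra isomorphic to $\Lambda_0$ and the second is a two-sided ideal. So $\Lambda_0$ is a retract of $\Lambda$, and the conjecture fails for $\Der(\Lambda)$ by Theorem \ref{main_fd}(1) and Corollary \ref{transfer_rings}(3).

The functor $F=-\Lotimes_\Lambda\mathcal U:\Der(\Lambda)\to\Der(X)$ is compact, so its right adjoint $G={\bf R}\Hom(\mathcal U,-)$ preserves coproducts. By Lemma \ref{bundle}, the unit of the adjunction is invertible on $\Lambda$, and therefore on all of $\Der(\Lambda)$. Proposition \ref{transfer}(2) concludes the proof.
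\end{proof}

\begin{remark}
The ring of Theorem \ref{main_effective} is Noetherian on the right only. We do not know whether part (1) of Question \ref{question} has a positive answer for rings which are effective on both sides, nor whether the telescope conjecture holds for $\PP^2_k$ itself.
\end{remark}

\end{document}
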